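\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\hole}{\Box}
\newcommand{\lex}{<_{\mathrm{lex}}}
\newcommand{\ch}{\mathrm{child}}
\newcommand{\nx}{\mathrm{next}}
\newcommand{\cca}{\mathrm{cca}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cert}{\mathrm{cert}}
\newcommand{\on}{\mathrm{on}}
\newcommand{\lines}{\mathrm{lines}}
\newcommand{\Mm}{\mathcal M}
\newcommand{\BS}{\mathcal B\Sigma}

\title{The limit of decidability in the\\ quantifier alternation hierarchy for trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether a given regular language of finite trees can be defined with a
fixed number of quantifier alternations. With the descendant and child
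relations, we prove that this is undecidable already for $\Sigma_2$, that is,
for the prefix $\exists^*\forall^*$, and for every class above it in the
hierarchy. For $\Delta_2$, the class just below, we give a decidable
characterization by an algebraic identity. Both results remain true with the
sibling order, next sibling and closest common ancestor. Without the child and
next sibling relations, undecidability starts exactly one level higher:
definability in $\Sigma_n$ is decidable if and only if $n\le 2$.
\end{abstract}

\section{Introduction}

A fragment of first-order logic has a decidable characterization when an
algorithm can tell, from an automaton, whether the recognized language is
defined by a sentence of the fragment. The fragments considered here are those
of the quantifier alternation hierarchy. A $\Sigma_n$ sentence has $n$ blocks of
quantifiers, the first one existential, and a $\Pi_n$ sentence is the negation
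of one. A language is in $\Delta_n$ if it has definitions of both kinds, and in
$\BS_n$ if it is a Boolean combination of $\Sigma_n$ languages.

For words, decidable characterizations have been found for higher and higher
levels. Pin and Weil~\cite{pw} characterized $\Sigma_2$ and $\Delta_2$, Place
and Zeitoun~\cite{pz19} treated $\BS_2$ and $\Sigma_3$, and later work reached
$\Sigma_4$~\cite{place} and $\BS_3$~\cite{pz26}. Adding the successor relation
to the order affects none of these decidability results.

For trees, Benedikt and Segoufin~\cite{bes} characterized first-order logic with
the child relation alone. With the descendant relation, Boja\'nczyk, Segoufin
and Straubing~\cite{bss} characterized $\BS_1$, and Boja\'nczyk and
Segoufin~\cite{bs} characterized $\Delta_2$, with and without the lexicographic
order. The latter paper is our starting point. It proposes to understand
first-order logic on trees by climbing the hierarchy, and it ends with two
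questions. One is to characterize $\Sigma_2$. The other is what happens when the
child, next sibling or closest common ancestor predicate is added.

We determine how far the hierarchy can be climbed. All our signatures contain
the descendant relation; they are listed in Section~\ref{sec:logic}.

\begin{thm}\label{thm:summary}\
\begin{enumerate}[(1)]
\item With the child predicate, definability of a regular tree language in
$\Sigma_n$ is decidable if and only if $n=1$, and definability in $\Delta_n$ is
decidable if and only if $n\le2$.
\item Without the child predicate, definability in $\Sigma_n$ is decidable if
and only if $n\le2$.
\end{enumerate}
\end{thm}

Thus a single alternation can make the problem undecidable, at a level which is
well understood on words. Also, unlike the successor on words, the child
predicate changes which levels are decidable. Our main contribution is the
undecidability, at the optimal levels, together with the characterization of
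$\Delta_2$ for the richer signatures. The decidable part of (2) is a short
combination of results on well-quasi-orders and cost functions. We include it to
show that the bound is exact.

The reduction starts from an observation of Potthoff~\cite{potthoff}. A formula
can compute the parity of the depth of a balanced binary tree by quantifying a
path that turns left and right alternately. The turns of the path store one bit.
In our trees, the two ways down from a node are named by the two ends of an edge
of an infinite graph, and a universal formula cannot rely on seeing the end that
was not taken. We prove that storing a bit then requires a 2-colouring of the
graph which the formula can read. The existence of such a colouring is
undecidable, by a variation on a theorem of Barcel\'o, Figueira and
Morvan~\cite{bfm} on regular colourings of automatic graphs. An earlier
undecidability result about regular tree languages, proved by different means,
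concerns separation by deterministic tree-walking automata~\cite{twa}.

\section{Trees, forests and languages}

\subsection{Trees, forests and contexts}
We use the notation of~\cite{bs}. Trees are finite, ordered and unranked, with
labels from a finite alphabet. A forest is a sequence $t_1+\dots+t_r$ of trees,
and $as$ is the tree with a root labelled $a$ above the forest $s$. A
\emph{context} is a forest in which one leaf is a hole $\hole$. We write $ps$ and
$pq$ for the result of putting a forest $s$, or a context $q$, in the hole of
$p$. If $t=ps$, then $s$ is a \emph{subforest} of $t$.

A language is regular if it is definable in monadic second-order logic (MSO). We
will use the following case of the decidability of boundedness for cost MSO. It
passes from binary to unranked trees through the usual encoding.

\begin{thm}[Colcombet and L\"oding~\cite{cl}]\label{thm:cl}
Given a regular tree language $L$ and an MSO formula $\varphi(X)$, one can decide
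whether there is a number $K$ such that every tree in $L$ satisfies $\varphi(X)$
for some set $X$ of at most $K$ nodes.
\end{thm}

\subsection{Forest algebras}
Two forests $s,s'$ have the same \emph{type} for a language $L$ if
$ps\in L\Leftrightarrow ps'\in L$ for all contexts $p$. Two contexts have the
same type if they act in the same way on forest types. The types form the
\emph{syntactic forest algebra} $(H,V)$ of $L$~\cite{bw}, where $H$ is written
additively and $V$ multiplicatively. It is finite and computable when $L$ is
regular. The idempotent power of an element $v$ of a finite monoid is written
$v^\omega$.

We also need the factorization forest theorem~\cite{simon}. For every morphism
from words to a finite monoid, every nonempty word has a parse tree whose height
is bounded in terms of the monoid, and in which each inner node either has two
children, or has children that are all mapped to the same idempotent.

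\section{Logic}\label{sec:logic}

\subsection{The problem}
A \emph{signature} $\sigma$ contains the label tests and the relation $x<y$,
which says that $x$ is a strict ancestor of $y$. It may also contain the
lexicographic order $\lex$, the relation $\ch$, and the ternary relation
$\cca(x,y)=z$ for the closest common ancestor. If it contains both $\lex$ and
$\ch$, it may contain the next sibling relation $\nx$. The \emph{full} signature
has all these predicates. Equality is always available.

For a fixed class, such as $\Sigma_n(\sigma)$, the problem is to decide whether a
given regular tree language belongs to it. By complementation, $\Sigma_n$ and
$\Pi_n$ give equivalent problems.

\subsection{Basic properties of $\Sigma_m$}
To compare parts of trees, we make their boundaries visible. The \emph{frame} of
a nonempty forest $s$ is the tree $\top({\vdash}+s+{\dashv})$. The frame of a
context $p$ is the frame of $p({\triangleleft}+{\triangleright})$. The added
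nodes have fresh labels and are named by constants.

Let $\Sigma_{0,k}$ be the quantifier-free formulas. Let $\Sigma_{m+1,k}$ be the
positive Boolean combinations of formulas $\exists x_1\cdots x_k\,\neg\psi$ with
$\psi\in\Sigma_{m,k}$. Up to equivalence, $\Sigma_m$ is the union of the classes
$\Sigma_{m,k}$. For two nonempty forests, or two contexts, we write
\[
s\preceq_{m,k}s'
\]
if every $\Sigma_{m,k}$ sentence true in the frame of $s$ is true in the frame of
$s'$. The associated equivalence $\equiv_{m,k}$ has finitely many classes. Upward
closed sets are defined on frames by $\Sigma_m$ sentences, and downward closed
sets by $\Pi_m$ sentences. A language in $\Sigma_m$ is upward closed for all
large $k$. Note also that $\preceq_{m+1,k}$ implies $\equiv_{m,k}$.

In the next three lemmas, the alphabet, the signature, $m\ge0$ and $k$ are fixed.
The lemmas are standard; the last two abstract the pumping argument
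of~\cite[Section~4]{bs}.

\begin{lem}\label{lem:comp}
The operations $s+s'$, $s+\hole$, $\hole+s$, $ps$ and $pq$ are monotone for
$\preceq_{m,k}$, also when some nodes are named by further constants. For all
large $N$ and all contexts $p$, we have $p^N\equiv_{m,k}p^{N+1}$.
\end{lem}
\begin{proof}
The frame of the result has a quantifier-free interpretation in the disjoint
union of the frames of the arguments. For instance, a node $y$ of $s$ is a child
of a node $x$ of $p$ in $ps$ if and only if $\ch(x,\triangleleft)$ and
$\ch(\top,y)$ hold in the respective frames. Such interpretations preserve the
preorder. So do disjoint unions, by combining strategies in the
Ehrenfeucht--Fra\"iss\'e game.

The frame of $p^N$ is first-order interpretable, uniformly in $N$, in a linear
order with $N$ elements. Long linear orders agree on sentences of any given rank.
Finally, there are finitely many classes of contexts $p$ to consider.
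\end{proof}

We call the second statement of the lemma \emph{aperiodicity}. A \emph{part} of a
forest or context is a nonempty subforest of it, or a context inside it whose
hole is not filled with the empty forest.

\begin{lem}\label{lem:pins}
There is a number $K$ such that every nonempty forest or context $s$ has a set
$X$ of at most $K$ nodes with the following property. If $s'$ is obtained from
$s$ by replacing disjoint parts that avoid $X$ with $\preceq_{m,k}$-smaller ones,
then $s\preceq_{m+1,k}s'$.
\end{lem}
\begin{proof}
Up to equivalence, there are finitely many sentences $\exists\bar x\,\neg\psi$
with $\psi\in\Sigma_{m,k}$ and $|\bar x|=k$. For each one that holds in the frame
of $s$, put a tuple of witnesses in $X$. If $\psi$ were true of this tuple in the
frame of $s'$, then by Lemma~\ref{lem:comp} it would be true in the frame of $s$.
\end{proof}

\begin{lem}\label{lem:insert}
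For all large $i,j$, if $q\preceq_{m,k}p$ then $p^{i+j}\preceq_{m+1,k}p^iqp^j$.
\end{lem}
\begin{proof}
In $p^{i+K+1+j}$, one of the $K+1$ middle copies of $p$ avoids the set $X$ of
Lemma~\ref{lem:pins}. Replace it with $q$, and adjust the exponents by
aperiodicity.
\end{proof}

\section{Undecidability of $\Sigma_2(<,\ch)$ and $\Sigma_3(<)$}

We reduce from the halting problem for deterministic two-counter machines started
with zero counters, which is undecidable~\cite{minsky}. Our main result leaves a
gap of one level between the two outcomes.

\begin{thm}[Undecidability]\label{thm:main}
Given $n\ge2$ and a two-counter machine $\Mm$, one can compute a regular tree
language $L_n$ such that:
\begin{enumerate}[(1)]
\item if $\Mm$ halts, then $L_n$ is in $\Pi_n(<,\ch)$, and it is in $\Pi_n(<)$
when $n\ge3$;
\item if $\Mm$ does not halt, then $L_n$ is not in $\Sigma_{n+1}$, even over the
full signature.
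\end{enumerate}
\end{thm}

We first draw the consequence for the individual classes.

\begin{cor}\label{cor:undec}
Suppose that $n\ge3$, or that $n=2$ and $\sigma$ contains $\ch$. Then definability
is undecidable for each of $\Sigma_n(\sigma)$, $\Pi_n(\sigma)$, $\BS_n(\sigma)$
and $\Delta_{n+1}(\sigma)$.
\end{cor}
\begin{proof}
The last three classes lie between $\Pi_n(\sigma)$ and $\Sigma_{n+1}(\sigma)$, so
each contains $L_n$ if and only if $\Mm$ halts. For the first one, take the
complement.
\end{proof}

The proof of Theorem~\ref{thm:main} takes four sections.
Section~\ref{sec:colour} turns $\Mm$ into a graph, and Section~\ref{sec:L} turns
the graph into a tree language $L$. Section~\ref{sec:hide} defines $L_n$ from $L$
and proves (1). Section~\ref{sec:lower} proves (2).

\section{From machines to colourings}\label{sec:colour}

We may assume that the states of $\Mm$ are divided into even and odd ones, and
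that every step changes the parity. Let $C$ consist of these states and two new
states $r,r'$. Let $c_0$ be the initial state.

The undirected graph $G$ has vertex set $C\times\mathbb N^3$. The third number is
a clock. Whenever $\Mm$ goes in one step from $(c,i_1,i_2)$ to $(c',i_1',i_2')$,
there is a \emph{step edge} between $(c,i_1,i_2,i_3)$ and $(c',i_1',i_2',i_3+1)$,
for every $i_3$. In addition, $G$ contains the path of length three
\[
z_0=(c_0,0,0,0),\quad (r,0,0,0),\quad (r',0,0,0),\quad z_1=(c_0,0,0,1).
\]
The edges are described by finitely many \emph{rules}. A rule gives two distinct
states. For each coordinate $j$, it either fixes the pair $(i_j,i'_j)$, or lets
it range over all pairs of one of the forms $(i,i)$, $(i,i+1)$, $(i+1,i)$.

We write $(c,i_1,i_2,i_3)\approx_T(c,i_1',i_2',i_3')$ if
$\min(i_j,T)=\min(i'_j,T)$ for all $j$. A \emph{threshold colouring} is a map from
vertices to $\{0,1\}$ which gives different colours to the ends of every edge,
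and which is constant on $\approx_T$-classes for some $T$. The next lemma adapts
the idea of~\cite{bfm}.

\begin{lem}\label{lem:colour}
The graph $G$ has a threshold colouring if and only if $\Mm$ halts.
\end{lem}
\begin{proof}
Suppose that $\Mm$ halts, and let $z$ be the last vertex of the run from $z_1$. By
determinism, the component of $z_1$ for the step edges is the set $Z$ of vertices
whose run ends in $z$. The clock bounds the length of these runs, so $Z$ is
finite. It does not contain $z_0$, whose run ends with a different clock value.
Colour each vertex by the parity of its state, and invert the colours on $Z$. Now
$z_0$ and $z_1$ have different colours, so we can choose a colour for all
vertices with state $r$, and one for all vertices with state $r'$, that suit the
added path. Since $Z$ is finite, this is a threshold colouring.

Suppose that $\Mm$ does not halt. After $T$ steps, the runs from $z_0$ and $z_1$
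reach $\approx_T$-equivalent vertices. A threshold colouring would therefore give
the same colour to $z_0$ and $z_1$. But they are joined by a path of odd length.
\end{proof}

A \emph{cover} is a set of vertices that contains an end of every edge.

\begin{cor}\label{cor:covers}
If $\Mm$ does not halt, then any two covers that are unions of
$\approx_T$-classes intersect.
\end{cor}
\begin{proof}
If they were disjoint, each would contain exactly one end of every edge. The
characteristic function of either one would be a threshold colouring.
\end{proof}

\section{Storing a bit in a path}\label{sec:L}

The alphabet $B$ has the letters $\star,d_0,d_1,\ell_1,\ell_2,\ell_3$, and two
letters $c,\bar c$ for each $c\in C$. We consider trees of the following shape.
\begin{enumerate}[(A)]
\item The root has label $\star$, and siblings have distinct labels. The children
of a $\star$-node have labels of the form $d_b$, $\ell_j$ or $c$. A child of a
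$c$-node has label $\star$. The children of an $\ell_j$-node have labels $\ell_j$
or $\bar c$. All other nodes are leaves.
\end{enumerate}
The $\star$-nodes are called \emph{main nodes}. Let $x$ be a main node. It is
\emph{open} if it has both a child $d_0$ and a child $d_1$. Its
\emph{$c$-successor}, if there is one, is the child of its child $c$. Its $j$-th
\emph{line} is the path of $\ell_j$-nodes that starts at a child of $x$; these
nodes are numbered from $0$. We say that $x$ \emph{shows} the vertex
$(c,i_1,i_2,i_3)$ if, for each $j$, node number $i_j$ of the $j$-th line has a
child $\bar c$.

The language $L$ consists of the trees that satisfy (A) and the following
conditions.
\begin{enumerate}[(A)]\setcounter{enumi}{1}
\item A main node with a $c$-successor shows some vertex with state $c$.
\item Every main node has a child $d_0$ or $d_1$. An open node shows exactly two
vertices, these form an edge of $G$, and the node has successors for both of
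their states.
\item There is a \emph{valuation}: a map $\val$ from main nodes to $\{0,1\}$ such
that each $x$ has a child $d_{\val(x)}$, and $\val(y)\ne\val(x)$ whenever $y$ is a
successor of $x$.
\end{enumerate}
By (C), every main node has a main node at or below it which is not open. Hence
the valuation is unique. The \emph{value} of a tree in $L$ is the value of its
root.

\begin{prop}\label{prop:upper}
The language $L$ is regular and can be computed from $\Mm$. If $\Mm$ halts, then
$L$ is in $\Pi_2(<,\ch)$.
\end{prop}
\begin{proof}
Condition (A) is in $\Pi_2$, and we assume it from now on. Being a $c$-successor
and showing a vertex with state $c$ are existential properties, so (B) is in
$\Pi_2$. A node shows exactly the two ends of an edge if and only if, for some
rule with states $c,c'$:
\begin{itemize}
\item it shows two vertices related as the rule prescribes;
\item no line has two nodes with a child $\bar c$, or two nodes with a child
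$\bar c'$, and no vertex with a third state is shown.
\end{itemize}
The first property is existential and the second is universal. Hence (C) is in
$\Pi_2$. Since (D) is an MSO property, $L$ is effectively regular.

Suppose that $\Mm$ halts, and fix a threshold colouring. It remains to express (D)
in $\Pi_2$, on trees that satisfy (A)--(C). We say that the $c$-successor of $x$
has \emph{hint} $b$ if $x$ shows a vertex with state $c$ and colour $b$. This is
an existential property, because colours depend only on $\approx_T$-classes. By
(B), every successor has a hint, and it may have both. The two successors of an
open node have one hint each, and these hints differ.

Let $\cert_b(x)$ say that either $x$ has no child $d_{1-b}$, or there are a
successor $y$ of $x$, a main node $z\ge y$ and a bit $b'$ such that:
\begin{itemize}
\item $y$ does not have hint $b$;
\item $z$ has neither the hint $1-b'$ nor a child $d_{1-b'}$;
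\item no two consecutive main nodes on the path from $y$ to $z$ have a common
hint.
\end{itemize}
The three items are universal, so $\cert_b$ is in $\Sigma_2$. We claim that if the
subtree of a main node $x$ has a valuation, then $\cert_b(x)$ holds if and only if
$\val(x)=b$.

Assume $\cert_b(x)$. The first alternative clearly gives $\val(x)=b$. In the
second one, each main node from $y$ to $z$ has exactly one hint, and the hints
alternate. The hint and the value of $z$ are both $b'$. So the value of $y$ is
also its hint, which is $1-b$, and $\val(x)=b$. Conversely, assume $\val(x)=b$. If
$x$ is not open, the first alternative holds. Otherwise we descend from $x$,
always taking the successor whose hint equals its value, until we reach a node $z$
that is not open. This path satisfies the three items.

Now (D) fails if and only if there are a main node $x$, a successor $y$ of $x$ and
a bit $b$ such that $\cert_b(y)$ holds and
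\[
x\text{ has no child }d_{1-b},\quad\text{or}\quad
\cert_{1-b}(y')\text{ holds for some successor $y'$ of $x$.}
\]
Indeed, by the claim this cannot happen when there is a valuation. When there is
none, take a lowest main node $x$ whose subtree has no valuation, and apply the
claim to its successors. Hence the negation of (D) is in $\Sigma_2$.
\end{proof}

\section{Hiding the labels}\label{sec:hide}

Let $n=m+1$, with $m\ge1$. We obtain $L_n$ from $L$ by turning the existence of a
node with a given label into a $\Sigma_m$ property.

\subsection{The language $L_n$}
Let $A$ be $B$ with the new letters $\bullet,\#_1,\dots,\#_m$. Let $\on_0(y)$ be
false, and let
\[
\on_{i+1}(y)\ =\ \exists z\ \big(y<z\ \wedge\ \#_{i+1}(z)\ \wedge\ \neg\on_i(z)\big).
\]
A node has \emph{tag} $a\in B$ if it has a child with label $a$ that satisfies
$\on_m$. This property is in $\Sigma_m(<,\ch)$. When $m\ge2$ it is in
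$\Sigma_m(<)$, because $\ch$ is in $\Pi_1(<)$.

A tree over $A$ belongs to $L_n$ if no node has two tags, the tagged nodes form a
nonempty connected set, and this set, labelled by the tags, is a tree in $L$. This
language is effectively regular.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The tagged nodes are connected if and only if any two of them have a tagged common
ancestor, possibly one of the two, and $y$ is tagged whenever $x<y<z$ with $x,z$
tagged. These conditions, nonemptiness, and uniqueness of tags all have the form
$\forall\bar x\,(\varphi\rightarrow\psi)$ with $\varphi,\psi\in\Sigma_m$. Such
sentences are in $\Pi_{m+1}$.

Take the $\Pi_2$ sentence for $L$ from Proposition~\ref{prop:upper}, with
negations pushed to the atoms. Restrict its quantifiers to tagged nodes. Replace a
test for label $a$ by a test for tag $a$, and a negated test by the disjunction of
the other tags. The result again has the above form. When $m\ge2$, both $\ch$ and
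its negation are in $\Sigma_m(<)$, so $\ch$ can be eliminated.
\end{proof}

\subsection{An encoding}\label{sec:enc}
From here to the end of Section~\ref{sec:lower}, we use the full signature. We fix
$k\ge1$, and write $\preceq_i$ and $\equiv_i$ for $\preceq_{i,k}$ and
$\equiv_{i,k}$. Let $N$ be large enough for aperiodicity and for
Lemma~\ref{lem:insert}, at all levels up to $m+2$.

We first build a present and an absent tag that are hard to tell apart, as in the
game proof that the hierarchy is strict~\cite{thomas}. Put $p_1=\bullet+\hole$ and
$q_1=\#_1+\hole$, and
\[
f_i^-=p_i^{2N}\bullet,\qquad f_i^+=p_i^Nq_ip_i^N\bullet,\qquad
p_{i+1}=\#_{i+1}f_i^++\hole,\qquad q_{i+1}=\#_{i+1}f_i^-+\hole.
\]
By induction and Lemma~\ref{lem:insert}, we have $q_i\preceq_{i-1}p_i$ and
$f_i^-\preceq_if_i^+$. Also by induction, the root of $af_i^+$ satisfies $\on_i$,
and the root of $af_i^-$ does not.

Call a nonempty forest \emph{blank} if no node with a label in $B$ satisfies
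$\on_m$. The $\equiv_m$-classes of blank forests form a finite aperiodic semigroup
under $+$. Let $J$ be a blank forest whose class is in the minimal ideal. This
ideal is a rectangular band, so
\begin{equation}\label{eq:J}
J+f+J\ \equiv_m\ J\qquad\text{whenever $f$ is blank or empty.}
\end{equation}
The encoding $E$ maps forests and contexts over $B$ to forests and contexts over
$A$. It commutes with $+$ and with substitution, and it is given on letters by
\[
E(a\hole)\ =\ J+\bullet\big(J+af_m^++J+\hole+J\big)+J.
\]
The tagged nodes of $E(t)$ are exactly the copies of the displayed $\bullet$.
Hence, for every tree $t$,
\begin{equation}\label{eq:E}
t\in L\iff\bullet E(t)\in L_n.
\end{equation}
We write $s\sqsubseteq s'$ for $E(s)\preceq_mE(s')$. The next lemma says that this
preorder behaves like the one for existential formulas.

\begin{lem}\label{lem:enc}\
\begin{enumerate}[(1)]
\item Let $s'$ be obtained from a tree or context $s$ by deleting subtrees that
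contain neither a root of $s$ nor the hole. Then $s'\sqsubseteq s$.
\item Let $p,q$ be products of contexts of the form $a(s+\hole+s')$. If
$p\ne\hole$ and $E(pp)\equiv_mE(p)$, then $p\sqsubseteq pqp$.
\end{enumerate}
\end{lem}
\begin{proof}
For a forest $s$, let $E^-(s)$ be defined like $E(s)$, with $f_m^-$ in place of
$f_m^+$. If $s$ is nonempty, then $E^-(s)$ is blank, it begins and ends with $J$,
and $E^-(s)\preceq_mE(s)$.

For (1), it is enough to delete one subtree $t$. Inside $E(s)$, the forest $E(t)$
is adjacent to a copy of $J$ on at least one side, say the left one.
By~\eqref{eq:J}, we have $J\equiv_mJ+E^-(t)\preceq_mJ+E(t)$. We conclude by
Lemma~\ref{lem:comp}.

For (2), recall that $f_m^-\equiv_{m-1}f_m^+$. Together with~\eqref{eq:J}, this
shows that every context $E(a(s+\hole+s'))$ is $\equiv_{m-1}$-equivalent to
$g=J+\bullet(J+\hole+J)+J$. Since $E(p)\equiv_mE(p)^N$, both $E(p)$ and $E(pqp)$
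are $\equiv_{m-1}$-equivalent to powers of $g$ with exponent at least $N$. By
aperiodicity, $E(pqp)\equiv_{m-1}E(p)$. Lemma~\ref{lem:insert} now gives
\[
E(p)\equiv_mE(p)^{2N}\preceq_mE(p)^NE(pqp)E(p)^N\equiv_mE(pqp).\qedhere
\]
\end{proof}

\section{Machines that do not halt}\label{sec:lower}

In this section $\Mm$ does not halt. The main step is the following proposition.

\begin{prop}\label{prop:twins}
There are trees $t_0,t_1\in L$, of values $0$ and $1$, with
$E(t_0)\preceq_{m+1}E(t_1)$.
\end{prop}

We need some notation. For a set $S$ which is a single vertex or an edge, let
$\lines(S)$ be the smallest forest of three lines that shows the vertices of $S$.
The leaves $\bar c$ are placed to the left of the next node of the line. For a
vertex $v$ with state $c$ and a bit $b$, put
\[
R(v)=\star(d_0+d_1+\lines(v)+c\hole),\qquad R_b(v)=\star(d_b+\lines(v)+c\hole).
\]
For a word $w=v_1v_2\cdots$ of vertices, put $R(w)=R(v_1)R(v_2)\cdots$ and
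$R_b(w)=R_b(v_1)R_{1-b}(v_2)\cdots$, with alternating bits. We have
$R_b(w)\sqsubseteq R(w)$ by Lemma~\ref{lem:enc}(1). If $t\in L$ has value
$b+|w|\bmod2$, then $R_b(w)t$ belongs to $L$ and has value $b$.

We first show how the proposition completes the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Take any edge $\{u,v\}$, with states $c$ and $c'$. For $b\in\{0,1\}$, consider the
context
\[
g_b=\star\big(d_0+\lines(\{u,v\})+c\hole+c't_b\big)\cdot R_1(u).
\]
The tree $t=g_1^{2N}(\star d_0)$ is in $L$. The tree
$t'=g_1^Ng_0g_1^N(\star d_0)$ is not, because the root of $t_0$ is a successor of
a node that must have value $0$. By Proposition~\ref{prop:twins} we have
$E(g_0)\preceq_{m+1}E(g_1)$, and Lemma~\ref{lem:insert} gives
$\bullet E(t)\preceq_{m+2}\bullet E(t')$. By~\eqref{eq:E}, the language $L_n$ is
not upward closed under $\preceq_{m+2,k}$. Since $k$ was arbitrary and $L_n$ does
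not depend on it, $L_n$ is not in $\Sigma_{m+2}=\Sigma_{n+1}$.
\end{proof}

\subsection{A game on words}
A word $w$ of vertices is \emph{flexible} if $R(w')\sqsubseteq R(w)$ for some word
$w'$ with $|w'|\not\equiv|w|\pmod2$. Every extension of a flexible word is
flexible.

Consider the game in which, at each step, Builder names an edge of $G$ and Chooser
picks one of its ends. A play is the word of vertices picked by Chooser. Builder
may adapt each edge to the earlier choices. This is possible in a tree, because
different branches can continue differently.

\begin{lem}\label{lem:game}
For some $h\ge1$, Builder has a strategy under which all plays of length $h$ are
flexible.
\end{lem}
\begin{proof}
Let $\mu(w)$ consist of the $\equiv_m$-class of $E(R(w))$ and the parity of $|w|$.
This is a morphism onto a finite monoid $M$. The $j$-th line of $R(v)$ is
$(\ell_j\hole)^{i_j+1}\bar c$, so by aperiodicity there is a $T$ such that
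$\approx_T$-equivalent vertices have the same image under $\mu$.

Let $W_0$ be the set of flexible words. Let $W_{i+1}$ consist of $W_i$ and the
words $w$ such that $wu,wv\in W_i$ for some edge $\{u,v\}$. A word is \emph{safe}
if it belongs to no $W_i$. We must show that the empty word is not safe. We will
show that no word is.

Whether $w$ is safe depends only on $\mu(w)$. If $w$ is safe, then the vertices
$v$ with $wv$ safe form a cover, which is a union of $\approx_T$-classes.
Corollary~\ref{cor:covers} therefore gives:
\begin{quote}
$(*)$ if $w$ and $w'$ are safe, then $wv$ and $w'v$ are safe for some vertex $v$.
\end{quote}
Suppose that safe words exist. Choose one, $w$, such that the right ideal
$\mu(w)M$ is minimal among those of safe words. Then every safe extension of $w$
has an extension whose image is $\mu(w)$ again.

Choose a vertex $v$ with $wv$ safe. By $(*)$, we can extend $w$ and $wv$ by the
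same infinite sequence of vertices so that both remain safe. By Ramsey's theorem,
this sequence has a prefix $w_1e$ in which $e$ is nonempty and $\mu(e)$ is
idempotent. By the choice of $w$, there are words $w_2,w_3$ with
\[
\mu(w\,w_1e\,w_2)=\mu(w)=\mu(w\,v\,w_1e\,w_3).
\]
Consider the words
\[
\hat w=w\,w_1\,e\,(w_2\,v\,w_1)\,e\,w_3\qquad\text{and}\qquad w'=w\,w_1\,e\,w_3.
\]
We have $\mu(\hat w)=\mu(wvw_1ew_3)=\mu(w)$. Hence $\hat w$ is safe, and
$|\hat w|\equiv|w'|+1\pmod 2$. On the other hand, Lemma~\ref{lem:enc}(2) applied
to $p=R(e)$ gives $R(w')\sqsubseteq R(\hat w)$. So $\hat w$ is flexible, a
contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:twins}}
Let $K\ge1$ be the bound of Lemma~\ref{lem:pins} for $m$, $k$ and the alphabet
$A$. Builder plays the strategy of Lemma~\ref{lem:game} for $2K+1$ rounds of $h$
steps, starting afresh in each round. The tree $t_0$ has one main node for each
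play $w$ of length at most $(2K+1)h$, and we call $|w|$ the \emph{level} of this
node. If $w$ has maximal length, its subtree is $t(w)=\star d_b$ with
$b=|w|\bmod2$. Otherwise Builder names an edge $\{u,v\}$ after $w$, with states
$c,c'$, and
\[
t(w)=\star\big(d_0+d_1+\lines(\{u,v\})+c\,t(wu)+c'\,t(wv)\big).
\]
The tree $t_0=t(\varepsilon)$ belongs to $L$, and the value of each main node is
the parity of its level.

Let $X$ be the set given by Lemma~\ref{lem:pins} for $E(t_0)$. Each node of $X$
comes from a node of $t_0$; take the closest main node at or above that node.
Enlarge the resulting set to a nonempty set $Y$ of at most $2K$ main nodes, closed
under $\cca$. There is an $i\le2K$ such that no node of $Y$ has its level in the
interval $[ih,(i+1)h)$. Call a main node \emph{active} if its subtree meets $Y$.
We obtain $t_1$ from $t_0$ by two kinds of replacements.
\begin{itemize}
\item Let $x$ be an inactive successor of an active node, of level at most $ih$.
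Let $b=1-\val(x)$. Replace the subtree of $x$ with $\star d_b$. Since $x$ is open,
the new subtree is $\sqsubseteq$-smaller by Lemma~\ref{lem:enc}(1).
\item Let $x$ be an active node of level $ih$, and let $b=1-\val(x)$. Since $Y$ is
closed under $\cca$, there is exactly one active node $y$ of level $(i+1)h$ below
$x$. Let $p$ be the subtree of $x$ with a hole in place of the subtree of $y$. The
path from $x$ to $y$ spells a play $w$ of one round, so $w$ is flexible. Let $w'$
witness this. By Lemma~\ref{lem:enc}(1),
\[
R_b(w')\sqsubseteq R(w')\sqsubseteq R(w)\sqsubseteq p.
\]
Replace $p$ with $R_b(w')$.
\end{itemize}
The encodings of the replaced parts are disjoint and avoid $X$. Hence
$E(t_0)\preceq_{m+1}E(t_1)$.

After a replacement of the first kind, the subtree at $x$ is in $L$ and has value
$b$. The same holds for the second kind, because
$\val(y)\equiv\val(x)+h\equiv b+|w'|\pmod2$. The active nodes of level below $ih$
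are still open and still have both successors, so their values can all be
inverted. The root is active, and therefore $t_1$ belongs to $L$ and has value
$1$. \qed

\section{Characterization of $\Delta_2$}

We now show that Corollary~\ref{cor:undec} cannot be extended to $\Delta_2$. Fix
any signature $\sigma$ and a regular tree language $L$. Let $\alpha$ map forests
and contexts to their types in the syntactic forest algebra $(H,V)$. For
$v,w\in V$, we write $w\trianglelefteq v$ if for every $k$ there are contexts
$q\preceq_{1,k}p$ with $\alpha(q)=w$ and $\alpha(p)=v$.

\begin{thm}[Effective characterization of $\Delta_2$]\label{thm:delta}
The language $L$ is in $\Delta_2(\sigma)$ if and only if
\begin{equation}\label{eq:id}
v^\omega wv^\omega=v^\omega\qquad\text{for all }w\trianglelefteq v,
\end{equation}
and, in case $\sigma$ does not contain $\lex$, the monoid $H$ is commutative.
\end{thm}

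This is the identity of~\cite{bs}, with $\trianglelefteq$ in place of the piece
relation used there. Identities indexed by inseparable pairs are used on words
in~\cite{pz19}. Before proving the theorem, we show that its condition can be
tested.

\begin{lem}\label{lem:sep}
Let $\sigma$ contain $\ch$ or $\cca$. Let $M_1,M_2$ be regular tree languages,
closed under reordering siblings if $\sigma$ does not contain $\lex$. One can
decide whether some $\Sigma_1(\sigma)$ sentence is true on all of $M_1$ and false
on all of $M_2$.
\end{lem}
\begin{proof}
Both $\cca$ and its negation are existentially definable from $<$ and $\ch$, so we
may assume that $\sigma$ contains $\cca$. A sentence as required exists if and
only if every $t\in M_1$ has a nonempty set $X$ of boundedly many nodes, closed
under $\cca$, such that the induced structure $t|X$ embeds in no tree of $M_2$.
For one direction, close the witnesses under $\cca$. For the other, take the
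disjunction of the descriptions of these finitely many structures.

By Theorem~\ref{thm:cl}, it is enough to express the condition on $X$ in MSO. We
represent $t|X$ as a tree with nodes $X$. If $\ch$ is in $\sigma$, a flag on each
node tells whether it was a child in $t$ of its new parent. If $\nx$ is in
$\sigma$, another flag tells whether it was the next sibling in $t$ of its new
left neighbour. This tree is MSO-interpretable in $(t,X)$. The trees in which
$t|X$ embeds are obtained from it by inserting a single-rooted or empty context
above each node, and forests among the children of each node, followed by a
reordering if $\lex$ is absent. The flags only constrain which insertions are
empty. An MSO formula can guess the types for $M_2$ of the insertions, and which
of them are empty, and evaluate the result.
\end{proof}

\begin{cor}\label{cor:delta}
For every signature $\sigma$, definability in $\Delta_2(\sigma)$ is decidable.
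\end{cor}
\begin{proof}
The two signatures with neither $\ch$ nor $\cca$ are treated in~\cite{bs}. For the
others, first test commutativity if it is required. The relation
$w\trianglelefteq v$ fails exactly when an existential sentence separates the
frames of contexts of type $w$ from those of type $v$. So $\trianglelefteq$ is
computable by Lemma~\ref{lem:sep}, and we can test~\eqref{eq:id}.
\end{proof}

We begin the proof of Theorem~\ref{thm:delta} with the easier implication. Let $L$
be in $\Delta_2(\sigma)$. Commutativity is clear when $\lex$ is absent. Being a
tree is a $\Delta_2(<)$ property of forests. So there is a $k\ge1$ such that
forests related by $\preceq_{2,k}$ are both in $L$ or both outside it. Let
$q\preceq_{1,k}p$. If $p=\hole$ then $q=\hole$. Otherwise $ps$ is nonempty for
every forest $s$, and Lemma~\ref{lem:insert} gives
$rp^{2N}s\preceq_{2,k}rp^Nqp^Ns$ for all contexts $r$ and all large $N$. This
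proves~\eqref{eq:id}.

The converse follows from the next proposition.

\begin{prop}\label{prop:delta}
Under the conditions of Theorem~\ref{thm:delta}, there is a $K$ such that
$t\preceq_{2,K}t'$ implies $\alpha(t)=\alpha(t')$.
\end{prop}

Indeed, $L$ and its complement are then upward closed, so both are defined by
$\Sigma_2$ sentences on frames. The frame of a tree has a quantifier-free
interpretation in the tree with its root as a parameter, and the root can be
quantified in $\Sigma_2$. Hence $L$ is in $\Delta_2(\sigma)$.

We prove the proposition in the rest of this section. If $\lex$ is absent, we
identify forests, and contexts, that differ only in the order of siblings. This
affects neither $\alpha$ nor the preorders.

\subsection{Cutting forests}
The unordered case of the next lemma adapts an argument
of~\cite[Section~8]{bs}.

\begin{lem}\label{lem:cut}
For every $k$ there is a $K$ such that, for all nonempty forests $s,s_1,s_2,t$ and
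contexts $p$:
\begin{enumerate}[(1)]
\item if $s_1+s_2\preceq_{2,K}t$, then $t=t_1+t_2$ with $s_i\preceq_{2,k}t_i$;
\item if $ps\preceq_{2,K}t$, then $t=p's'$ with $p\preceq_{2,k}p'$ and
$s\preceq_{2,k}s'$.
\end{enumerate}
\end{lem}
\begin{proof}
In each case we give a $\Sigma_2$ sentence which is true on the left and implies
the conclusion for $t$. For a fixed $k$ only finitely many sentences arise, and
this determines $K$.

For (1) with $\lex$, quantify the last root $x$ of the first summand. Being a root
is a universal property. Given $x$, the frames of both summands have
quantifier-free interpretations. So we can say in $\Sigma_2$ that the summands are
nonempty and lie above $s_1$ and $s_2$.

Consider (1) without $\lex$. Let $N$ be large. In each $s_i$, and for each
$\equiv_{2,k}$-class, mark $N$ of the trees of this class, or all of them if there
are fewer. The sentence quantifies distinct roots, one for each marked tree. It
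says that their trees are $\preceq_{2,k}$-above the corresponding marked trees,
and that every other tree is $\preceq_{1,k}$-below some unmarked tree of
$s_1+s_2$. The last condition is universal. With $\ch$, we impose it on the
subtrees of the other children of $\top$. Without $\ch$, we impose it on the
subtrees of all nodes outside the quantified trees. This is equivalent, because a
subtree is then $\preceq_{1,k}$-below the tree that contains it.

If $t$ satisfies this sentence, put each quantified tree in the summand $t_i$ that
corresponds to its marked tree. Put each other tree $r'$ in a summand $t_i$ such
that $r'\preceq_{1,k}r$ for an unmarked tree $r$ of $s_i$. By aperiodicity, $s_i$
is $\equiv_{2,k}$-equivalent to the sum of its marked trees. This sum contains $N$
trees equivalent to $r$, so adding $r'$ moves it up in $\preceq_{2,k}$, by
Lemma~\ref{lem:insert}. Hence $s_i\preceq_{2,k}t_i$.

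For (2), if $p$ ends with a letter $a\hole$, quantify this node and argue as in
the first case. In general $p=p_0(f+\hole+f')$, where $p_0$ is empty or ends with
a letter, and we combine this case with (1).
\end{proof}

\subsection{Contexts as words}
Since $V$ is finite, we can fix $k\ge2$ such that $q\preceq_{1,k}p$ implies
$\alpha(q)\trianglelefteq\alpha(p)$. Let $\beta$ map nonempty forests and contexts
to their $\equiv_{1,k}$-classes, and let $\gamma=(\alpha,\beta)$. Both maps are
compatible with the operations of Lemma~\ref{lem:comp}. Let $\omega$ be a common
idempotent exponent for the $\gamma$-values of contexts. By~\eqref{eq:id} and
aperiodicity,
\begin{equation}\label{eq:gamma}
\beta(q)=\beta(p)\quad\Longrightarrow\quad\gamma(p^\omega qp^\omega)=\gamma(p^\omega).
\end{equation}
In particular, if $u$ is the $\gamma$-value of a context, then
\begin{equation}\label{eq:loop}
\beta(q)=\beta(p)\ \text{ and }\ u\gamma(p)=u\quad\Longrightarrow\quad u\gamma(qp^\omega)=u.
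\end{equation}

\begin{lem}\label{lem:blocks}
Every sequence of contexts can be cut into a bounded number of blocks, each of
which is a single member of the sequence or is declared \emph{free}, with the
following property. The $\gamma$-value of the product does not change when the
free blocks are simultaneously replaced by contexts with the same $\beta$-values.
\end{lem}
\begin{proof}
We use induction on the height of a factorization forest for $\gamma$. At a binary
node, concatenate the two decompositions. Consider a node with at least three
children, all with the same idempotent value $e$. Decompose the first and the last
child by induction, and make all the other children one free block. If this block
is replaced by $q$, then $e\gamma(q)e=e$ by~\eqref{eq:gamma}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:delta}}
We use a top-down induction, which develops the one in~\cite[Section~7]{bs}. A
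\emph{position} is a pair $(u,b)$, where $u$ is the $\gamma$-value of a context
and $b$ is the $\beta$-value of a nonempty forest. A context $p$ \emph{leads} from
$(u,\beta(p)b)$ to $(u\gamma(p),b)$. This defines a reachability preorder on the
finite set of positions. We write $\sim$ for mutual reachability.

\begin{lem}\label{lem:stable}
If $\beta(q)=\beta(p)$ and $(u,\beta(p)b)\sim(u\gamma(p),b)$, then also
$(u,\beta(p)b)\sim(u\gamma(q),b)$.
\end{lem}
\begin{proof}
Let $r$ lead back from $(u\gamma(p),b)$, so that $u\gamma(pr)=u$ and
$\beta(rp)b=b$. By~\eqref{eq:loop}, we have $u\gamma(qr(pr)^\omega)=u$. Hence
$r(pr)^\omega$ leads back from $(u\gamma(q),b)$.
\end{proof}

We prove that for every position $(u,b)$ there is a $K\ge k$ such that
\begin{equation}\label{eq:claim}
\beta(t)=b\ \text{ and }\ t\preceq_{2,K}t'\quad\Longrightarrow\quad u\gamma(t)=u\gamma(t').
\end{equation}
The proposition is the case $u=\gamma(\hole)$. Note that the assumptions imply
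$\beta(t')=b$. By induction, some $K_0\ge k$ works for all positions that are
reachable from $(u,b)$ and not equivalent to it. If $t=ps$ with $\beta(t)=b$ and
$s$ nonempty, we call this occurrence of $s$ \emph{stable} when
$(u\gamma(p),\beta(s))\sim(u,b)$.

\medskip\noindent\emph{Case 1: in some forest $t=p(s_1+s_2)$ with $\beta(t)=b$,
both $s_1$ and $s_2$ are stable.}
Let $r_1$ and $r_2$ lead from the positions of $s_1$ and $s_2$ back to $(u,b)$.
Consider the contexts
\[
e_1=p(r_1+s_2),\qquad e_2=p(s_1+r_2),\qquad q=p(r_1e_1^\omega t+r_2).
\]
We have $u\gamma(e_i)=u$ and $\beta(r_i)b=\beta(s_i)$, and hence $\beta(e_i)b=b$.
For every forest $s$ with $\beta(s)=b$, the context $p(r_1+r_2s)$ has the same
$\beta$-value as $e_1$. So~\eqref{eq:loop} gives
\[
u\gamma(qs)=u\gamma\big(p(r_1+r_2s)\,e_1^\omega\,t\big)=u\gamma(t).
\]
Moreover $\beta(q)=\beta(e_2)$. Using~\eqref{eq:loop} again, every $t'$ with
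$\beta(t')=b$ satisfies
\[
u\gamma(t')=u\gamma(qe_2^\omega t')=u\gamma(t).
\]
Thus $u\gamma(t')$ is the same for all such $t'$, and~\eqref{eq:claim} holds.

\medskip\noindent\emph{Case 2: there is no such forest.}
Let $\beta(t)=b$, and write $t=ps$ with $s$ a smallest stable subforest. Then $s$
is a leaf, or has the form $as_1$ or $s_1+s_2$ with each $s_i$ unstable. Write $p$
as a product of contexts $a\hole$, $f+\hole$ and $\hole+f$ with $f$ nonempty.
Every subforest of $t$ that contains $s$ is stable. Since we are not in Case~1,
all the forests $f$ are unstable.

Apply Lemma~\ref{lem:blocks} to this product. It presents $t$ as the value of an
expression of bounded size, built from free blocks, single letters and unstable
subforests. Let $t\preceq_{2,K}t'$. If $K$ is large enough, independently of $t$,
then repeated use of Lemma~\ref{lem:cut} presents $t'$ by an expression of the
same shape. Its free blocks have the same $\beta$-values as those of $t$. Its
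letters are the same, since $k\ge2$. Each unstable subforest $f$ has become a
forest $f'$ with $f\preceq_{2,K_0}f'$.

We transform $t$ into $t'$. First replace all the free blocks. This does not
change the $\gamma$-value. Then replace the forests $f$ one at a time. At each
step, the context $q$ around $f$ has the same $\beta$-value as the context around
$f$ in $t$. So the position $(u\gamma(q),\beta(f))$ is reachable from $(u,b)$. By
Lemma~\ref{lem:stable} it is not equivalent to $(u,b)$, because $f$ was unstable.
The induction hypothesis gives $u\gamma(qf)=u\gamma(qf')$. Hence
$u\gamma(t)=u\gamma(t')$. \qed

\section{No child predicate}

It remains to see that the child predicate is needed in Corollary~\ref{cor:undec}
when $n=2$. We combine Theorem~\ref{thm:cl} with the description of
$\exists^*\forall^*$ properties by bounded cores, due to Sankaran, Adsul and
Chakraborty~\cite{sac}. We use Kruskal's theorem~\cite{kruskal}: trees over a
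finite alphabet are well-quasi-ordered by the embeddings that respect labels, $<$,
$\lex$ and $\cca$.

\begin{prop}\label{prop:sigma2}
If $\sigma$ does not contain $\ch$, then definability in $\Sigma_1(\sigma)$ and in
$\Sigma_2(\sigma)$ is decidable.
\end{prop}
\begin{proof}
If $\lex$ is absent, first test that the given language $L$ is closed under
reordering siblings. By Kruskal's theorem, $L$ is in $\Sigma_1(\sigma)$ if and
only if it contains every tree that has a substructure in $L$. This is the
validity of an MSO sentence.

Call a set $Y$ of nodes of a tree $t$ \emph{closed} if it contains the root and,
in case $\sigma$ contains $\cca$, is closed under $\cca$. The substructure $t|Y$
is then a tree. A set $X$ is a \emph{core} if $t|Y\in L$ for all closed
$Y\supseteq X$. This is an MSO property. By Theorem~\ref{thm:cl}, it is enough to
show that $L$ is in $\Sigma_2(\sigma)$ if and only if the trees in $L$ have cores
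of bounded size.

The witnesses of an $\exists^*\forall^*$ sentence form a core, because universal
formulas pass to substructures. Conversely, suppose that $K$ nodes always suffice.
Consider the trees with distinguished nodes $x_0,\dots,x_K$, where $x_0$ is the
root. Among them, the property that the distinguished nodes do not form a core is
preserved by embeddings. By Kruskal's theorem it has finitely many minimal models,
so it is defined by an existential formula $\theta$. A tree with a core is in $L$,
so $L$ is defined by
$\exists x_0\cdots x_K\,(\forall y\ x_0\le y)\wedge\neg\theta$.
\end{proof}

Theorem~\ref{thm:summary} follows. Its negative parts are in
Corollary~\ref{cor:undec}. With the child predicate, $\Sigma_1$ and $\Delta_1$ are
decidable by Lemma~\ref{lem:sep}, applied to a language and its complement, and
$\Delta_2$ is decidable by Corollary~\ref{cor:delta}. The remaining cases are in
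Proposition~\ref{prop:sigma2}.

\section{Discussion}

With the child predicate, $\Delta_2$ is the last class of the hierarchy that has a
decidable characterization. One can decide whether a language and its complement
are both in $\Sigma_2(<,\ch)$, but not whether the language alone is. In
particular, no effectively testable family of identities or inequalities describes
$\Sigma_2(<,\ch)$ or $\Sigma_3(<)$. Nor is there a computable bound on the size of
a defining sentence in these classes in terms of the size of an automaton.

We have settled every class $\Sigma_n$, but not all the intermediate ones. This
paper does not treat $\BS_1$ with the child predicate, or $\BS_2$ and $\Delta_3$
without it. It also leaves aside signatures that have the next sibling relation
without both $\ch$ and $\lex$. Finally, the encoding of Section~\ref{sec:enc} uses
unbounded branching to hide the position of a node among its siblings, so finding
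the exact thresholds for binary trees will require a different encoding.

\end{document}
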